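\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hpi}{\mathcal H_\pi}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\Loc}{\mathcal S}
\newcommand{\CD}{\mathcal A}
\newcommand{\Dir}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Localized lattice orbits and the critical density]
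{On localized lattice orbits\\ and the critical density in semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E46, 22E40, 30H20, 42C15}

\begin{document}

\begin{abstract}
The density theorem decides when finitely many lattice orbits of a discrete series
representation can form a Parseval frame or an orthonormal sequence. We show that, for a
semisimple Lie group, localized vectors cannot come near the critical density: both density
inequalities improve by an explicit multiple of the Euler characteristic of the lattice.
For cocompact Fuchsian groups the improved conditions are also sufficient. In the Bergman
space of weight $k>2$, the critical density $(k-1)/4\pi$ splits into $k/4\pi$ for frames and
$(k-2)/4\pi$ for orthonormal sequences. The same two values govern non-tight expansions with
integrable windows.
\end{abstract}

\maketitle

\section{Introduction}

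A classical question, going back to Perelomov \cite{Pe}, asks when a Bergman space is spanned
by the orbit of a function under a Fuchsian group. Write $\omega(z)=1-|z|^2$, and let
$dA=4\omega^{-2}\,dx\,dy$ be the hyperbolic area on the unit disk $\D$. The \emph{Bergman
spaces} of weight $k>2$ are
\[
  A^p_k=\big\{F\in L^p(\D,dA):\ \omega^{-k/2}F\text{ is holomorphic}\big\},
  \qquad 1\le p\le\infty .
\]
The group $G=\PSL(2,\R)$ of automorphisms of $\D$ acts on them projectively, by
\begin{equation}\label{eq:action}
  \pi_k(x)^{-1}F(z)=\big(x'(z)/|x'(z)|\big)^{k/2}\,F(x(z)).
\end{equation}
Given a lattice $\Gamma\subset G$ and \emph{windows} $g_1,\dots,g_m\in A^2_k$, consider, for
$\pi=\pi_k$, the system
\begin{equation}\label{eq:system}
  \big(\pi(\gamma)g_i\big)_{\gamma\in\Gamma,\ 1\le i\le m}.
\end{equation}
The area of $\Gamma\backslash\D$ is $2\pi|\chi(\Gamma)|$, where $\chi(\Gamma)$ is the orbifold
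Euler characteristic. Thus \eqref{eq:system} has \emph{density} $m/(2\pi|\chi(\Gamma)|)$.
Windows making \eqref{eq:system} a Parseval frame exist exactly when the density is at least
$(k-1)/4\pi$. Windows making it orthonormal exist exactly when the density is at most
$(k-1)/4\pi$.

This is an instance of the \emph{density theorem} \cite{AS,Be,RV,En2}. Let $(\pi,\Hpi)$ be a
projective discrete series representation, of formal degree $d_\pi$, of a connected semisimple
Lie group $G$ with trivial center and no compact factors. Parseval frames and orthonormal
sequences of the form \eqref{eq:system} then exist if and only if
\begin{equation}\label{eq:density}
  m\ge d_\pi\vol(G/\Gamma),\qquad\text{respectively}\qquad m\le d_\pi\vol(G/\Gamma).
\end{equation}
The windows come from the comparison of projections in a von Neumann algebra, which gives no
information on their decay. Decay matters, because it is what allows an expansion to be
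truncated, and to be extended from $A^2_k$ to the spaces $A^p_k$ or to other coorbit spaces
\cite{FG}.

The problem of relating the quality of the windows to the distance from the critical value in
\eqref{eq:density} is raised in \cite[Section~1]{RV}. For nilpotent groups it is well
understood. Localized windows force strict inequalities \cite{GRRV,EV}, which is a form of the
Balian--Low theorem. Conversely, under Kleppner's condition, any strict inequality is enough
for smooth frames or Riesz sequences to exist \cite{BEV}. For semisimple groups, to our
knowledge, it has not been known which densities allow localized Parseval frames or
orthonormal sequences, even when $G=\PSL(2,\R)$.

We show that an entire interval of densities around the critical value is forbidden, for every
semisimple group. For Fuchsian groups we determine this interval exactly.

\subsection{Main results}

\subsubsection{A gap around the critical density}\label{sec:setting}

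Let $G$ be as above, let $K$ be a maximal compact subgroup, and let $2n=\dim G/K>0$. Let $\pi$
be an \emph{integrable} discrete series representation of a connected linear covering group of
$G$, regarded as a projective representation of $G$. For $x\in K\exp(H)K$, with $H$ in the
closed positive Weyl chamber, set $w(x)=e^{\rho_0(H)}$. Here $\rho_0$ is the half-sum of the
positive restricted roots, counted with multiplicity. We call $g\in\Hpi$ \emph{localized} if
\begin{equation}\label{eq:loc}
  |\ip{g}{\pi(x)u}|\le C\,w(x)^{-a},\qquad x\in G,
\end{equation}
for some $a>2$, some $C>0$ and some $K$-finite vector $u\neq0$. The condition $a>2$ says that
the envelope $w^{-a}$ is integrable. All $K$-finite vectors are localized, and every uniform
lattice admits a Parseval frame \eqref{eq:system} with finitely many localized windows
(Proposition~\ref{prop:many}).

Let $E_\pi$ be the irreducible finite-dimensional representation of the Lie algebra of $K$
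whose infinitesimal character is the Harish-Chandra parameter of $\pi$. Let $\chi(\Gamma)\ne0$
be the Euler characteristic of $\Gamma\backslash G/K$, understood as the Gauss--Bonnet
integral.

\begin{theorem}\label{thm:gap}
Let $\Gamma\subset G$ be a lattice and let $g_1,\dots,g_m\in\Hpi$ be localized.
\begin{enumerate}[label=(\roman*)]
\item If \eqref{eq:system} is a Parseval frame for $\Hpi$, then
\[
  m>d_\pi\vol(G/\Gamma)+2^{-n}\,|\chi(\Gamma)|\,\dim E_\pi .
\]
\item If \eqref{eq:system} is an orthonormal sequence, then
\[
  m<d_\pi\vol(G/\Gamma)-2^{-n}\,|\chi(\Gamma)|\,\dim E_\pi .
\]
\end{enumerate}
\end{theorem}

Since $|\chi(\Gamma)|$ is a fixed multiple of $\vol(G/\Gamma)$, the redundancy
$m/(d_\pi\vol(G/\Gamma))$ stays away from $1$ by an amount that depends only on $G$ and $\pi$.
In particular, the gap does not depend on the lattice or on the constants in \eqref{eq:loc}.

\subsubsection{Frames in Bergman spaces}

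For $G=\PSL(2,\R)$ we have $n=\dim E_\pi=1$, and \eqref{eq:loc} means that
$|g|\le C\omega^{1+\eps}$ for some $\eps>0$. We use this as the definition of a localized
function $g\in A^2_k$ for all real $k>2$. In this setting Theorem~\ref{thm:gap} has an exact
converse. Moreover, its conclusion persists if tightness is dropped and localization is
weakened to integrability.

\begin{theorem}\label{thm:frames}
Let $\Gamma\subset\PSL(2,\R)$ be a uniform lattice, let $k>2$ be real and let $m\ge1$.
The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $m>\frac k2\,|\chi(\Gamma)|$.
\item There are localized $g_1,\dots,g_m$ such that \eqref{eq:system} is a Parseval frame for
$A^2_k$.
\item There are $g_1,\dots,g_m\in A^1_k$ and $h_1,\dots,h_m\in A^1_k$ whose orbits form a pair
of dual frames for $A^2_k$.
\item There are $g_1,\dots,g_m\in A^1_k$ such that \eqref{eq:system} spans a dense subspace of
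$A^1_k$.
\end{enumerate}
\end{theorem}

Uniformity of the lattice is necessary for (ii); see Remark~\ref{rem:cusp}.

\subsubsection{Orthonormal sequences in Bergman spaces}

The dual result holds for all lattices.

\begin{theorem}\label{thm:ons}
Let $\Gamma\subset\PSL(2,\R)$ be a lattice, let $k>2$ be real and let $m\ge1$.
The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $m<\frac{k-2}2\,|\chi(\Gamma)|$.
\item There are localized $g_1,\dots,g_m\in A^2_k$ such that \eqref{eq:system} is orthonormal.
\item There are $g_1,\dots,g_m\in A^1_k$ and localized $h_1,\dots,h_m\in A_k^2$ whose orbits
are biorthogonal.
\item There are $g_1,\dots,g_m\in A^1_k$ such that no bounded sequence $c\ne0$ satisfies
$\sum_{\gamma,i}c_{\gamma,i}\,\pi_k(\gamma)g_i=0$ pointwise.
\end{enumerate}
\end{theorem}

For example, the modular group has a \emph{wandering vector} in $A^2_k$, that is, a vector
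with orthonormal orbit, exactly when $k\ge13$. It has a localized one exactly when $k>14$.

For groups other than $\PSL(2,\R)$ we do not claim that the constant in Theorem~\ref{thm:gap}
is optimal, and we do not treat non-tight frames.

\subsection{Technical overview and related work}

\subsubsection{Indefinite tensor products}

To prove Theorem~\ref{thm:gap} we tensor $\pi$ with a finite-dimensional representation that
preserves an indefinite Hermitian form. The product is a sum of discrete series
representations, on each of which the form is definite. Parseval's identity survives as an
identity between indefinite forms, and so the von Neumann dimensions of the positive parts
can be compared on their own. Such tensor products are the basis of the translation principle
\cite{Zu}. The use of flat indefinite bundles to detect characteristic numbers through
signatures goes back to Lusztig \cite{Lu}; see also \cite{Gr}.

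\subsubsection{Sampling, interpolation and characteristic classes}

The values $k/4\pi$ and $(k-2)/4\pi$ are the critical densities for sampling in $A^\infty_k$
and for interpolation in $A^1_k$; see \cite{Se} and \cite[Chapter~5]{HKZ}. In that theory the
windows are reproducing kernels. The new points in Theorems~\ref{thm:frames} and
\ref{thm:ons} are that no other integrable windows do better, and that tight or orthonormal
systems do equally well. For general windows we use Chern classes of families of automorphic
forms with varying multiplier systems. Vector bundles have been used for the Balian--Low
theorem on abelian groups in \cite{En1}.

At the critical density, Jones \cite{Jo} asked for an explicit generator of an orthonormal
basis, and Abreu \cite{Ab} recently gave a computable one for the modular group.
By Theorem~\ref{thm:ons}, no such generator is localized.

\subsubsection{Deformation and local spectral invariance}

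For Gabor systems, passing to the canonical tight frame preserves localization, by Wiener's
lemma \cite{GL}. No such principle is available on the groups considered here. Romero, van
Velthoven and Voigtlaender \cite{RVV} proved a substitute for operators that have a fixed
envelope and are close to the identity. We apply a version of it in many small steps along a
path of projections. At one end of the path are Bergman projections. At the other end there
is an almost orthonormal system concentrated at the points of $m$ orbits.

For frames, the path is given by a linearized vortex operator \cite{We}, whose zero modes
concentrate as in \cite{Ta}. For orthonormal sequences it is given by weights that develop
poles, as in \cite{BO}. In both cases the density condition makes a curvature term positive,
and this provides one integrable envelope for the whole path.

\subsection{Structure of the article}

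Section~\ref{sec:prelim} collects the facts on discrete series that we use, and
Section~\ref{sec:CD} treats convolution-dominated operators. Theorem~\ref{thm:gap} is proved
in Section~\ref{sec:gap}. Sections~\ref{sec:nec} and \ref{sec:suf} contain the necessary and
the sufficient conditions for Fuchsian groups, which are combined in Section~\ref{sec:proofs}.
Section~\ref{sec:ex} gives examples. Three routine proofs are postponed to the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

In Sections~\ref{sec:prelim}--\ref{sec:gap}, $G$ and $\pi$ are as in
Section~\ref{sec:setting}. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan
decomposition, with involution $\theta$. Let $\widetilde G$ be the analytic subgroup with Lie
algebra $\mathfrak g$ of the simply connected complex group. It is a finite cover of every
connected linear group with Lie algebra $\mathfrak g$, so $\pi$ is a representation of
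$\widetilde G$. We also write $K$ for the preimage of $K$ in $\widetilde G$. By means of a
Borel section $G\to\widetilde G$ that preserves the identity, representations of
$\widetilde G$ with a central character become projective representations of $G$.

Fix a Cartan subalgebra $\mathfrak t\subset\mathfrak k$ of $\mathfrak g$, with Weyl groups
$W_K\subset W$. Let $\Psi=\Psi_c\cup\Psi_n$ be a positive system, split into compact and
noncompact roots, and put $N=|\Psi|$. Note that $|\Psi_n|=n$. With $\rho$ and $\rho_c$ the
half-sums of $\Psi$ and $\Psi_c$, set
\[
  \varpi(\nu)=\prod_{\alpha\in\Psi}\frac{\ip\nu\alpha}{\ip\rho\alpha},\qquad
  \varpi_c(\nu)=\prod_{\alpha\in\Psi_c}\frac{\ip\nu\alpha}{\ip{\rho_c}\alpha}.
\]
Haar measure on $G$ is normalized so that $K\subset G$ has volume one and the volume form of
$G/K$ corresponds to the probability measure on the compact dual. By Hirzebruch's
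proportionality principle,
\begin{equation}\label{eq:euler}
  |\chi(\Gamma)|=|W/W_K|\,\vol(G/\Gamma).
\end{equation}
The \emph{frame operator} of \eqref{eq:system} is
$Sf=\sum_{\gamma,i}\ip f{\pi(\gamma)g_i}\pi(\gamma)g_i$. The system is a \emph{Bessel sequence}
if $S$ is bounded, and a \emph{Parseval frame} if $S=1$.

\subsection{Discrete series}

We use the following known facts.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D:par} The discrete series representations $\pi_\lambda$ of $\widetilde G$ are
indexed by their Harish-Chandra parameters $\lambda$, which are regular and $\Psi_c$-dominant.
The formal degree of $\pi_\lambda$ is $|\varpi(\lambda)|$. The $\mathfrak k$-module
$E_\lambda=E_{\pi_\lambda}$ has highest weight $\lambda-\rho_c$ and dimension
$\varpi_c(\lambda)$. See \cite{AS}.
\item\label{D:spin} Let $\Sigma^\pm$ be the half-spin modules of $\mathfrak p$, with
$\ch\Sigma^+-\ch\Sigma^-=\prod_{\beta\in\Psi_n}(e^{\beta/2}-e^{-\beta/2})$. As formal sums of
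$\mathfrak k$-modules,
\[
  \pi_\lambda|_K\otimes(\Sigma^+-\Sigma^-)=(-1)^n\sgn(\varpi(\lambda))\,E_\lambda .
\]
This is a form of Harish-Chandra's character formula; see \cite{Pa} and \cite[Section~4]{AS}.
\item\label{D:decay} If $\pi$ is integrable, there is $a>2$ such that all its $K$-finite
matrix coefficients are $O(w^{-a})$. See \cite{TV} and \cite[Theorems~8.47 and 8.48]{Kn}.
\item\label{D:dim} For a fixed cocycle, the von Neumann dimension $\dim_\Gamma$ is defined for
subrepresentations of multiples of the twisted regular representation $\ell^2(\Gamma)$. It is
additive, vanishes only on the zero space, and is preserved by bounded equivariant
isomorphisms. Moreover, $\dim_\Gamma\ell^2(\Gamma)=1$ and
$\dim_\Gamma\HH_{\pi_\lambda}=|\varpi(\lambda)|\vol(G/\Gamma)$. See \cite{AS,En2}.
\end{enumerate}
We choose $\Psi$ so that the parameter $\lambda$ of $\pi$ is dominant. Then
$d_\pi=\varpi(\lambda)$.

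\subsection{Envelopes}

The weight $w\ge1$ is continuous, submultiplicative and bi-$K$-invariant. It satisfies
$w(x^{-1})=w(x)$, and $w^{-a}\in L^1(G)$ for $a>2$. The next two lemmas are proved in the
appendix.

\begin{lemma}\label{lem:conv}
Let $a>b>1$. Then convolution with $w^{-a}$ is bounded on $L^2(G)$. Moreover, there is $C>0$
such that the convolution powers satisfy $(w^{-a})^{*j}\le C^jw^{-b}$ for all $j\ge1$.
\end{lemma}

\begin{lemma}\label{lem:bessel}
Let $\sigma$ be a finite direct sum of discrete series representations with a common central
character. Let $\eta\in\HH_\sigma$, and let $\phi$ be measurable with $|\phi|\lesssim w^{-a}$
for some $a>1$. Then $h=\int_G\phi(x)\sigma(x)\eta\,dx$ converges weakly, and $\sigma(\Gamma)h$
is a Bessel sequence for every lattice $\Gamma$.
\end{lemma}

For every unit vector $u\in\Hpi$, the orthogonality relations give the reproducing formula
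\begin{equation}\label{eq:repro}
  g=d_\pi\int_G\ip g{\pi(x)u}\,\pi(x)u\,dx,\qquad g\in\Hpi .
\end{equation}
Together with \ref{D:decay} and Lemma~\ref{lem:conv}, it shows that localization does not
depend on the $K$-finite vector $u$ in \eqref{eq:loc}. We fix such a $u$ of norm one. The
localized vectors form a $G$-invariant subspace $\Loc\subset\Hpi$, which contains the space
$\Hpi^0$ of $K$-finite vectors. By Lemma~\ref{lem:bessel}, their lattice orbits are Bessel
sequences.

\section{Convolution-dominated operators}\label{sec:CD}

\subsection{Local spectral invariance}

Let $Y$ be $G$ or $G/K$. Fix a compact, symmetric, bi-$K$-invariant unit neighborhood
$Q\subset G$, and let $\one_x$ denote multiplication by the indicator function of the image of
$xQ$ in $Y$. A bounded operator $T$ on $L^2(Y;\C^r)$ has \emph{envelope} $Cw^{-a}$ if
\[
  \|\one_xT\one_y\|\le C\,w(x^{-1}y)^{-a},\qquad x,y\in G .
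\]
Let $\CD$ be the set of operators having such an envelope for some $a>2$. Since
$\int_G\one_z\,dz=\vol(Q)$,
\begin{equation}\label{eq:product}
  \|\one_xTT'\one_y\|\le\frac1{\vol(Q)}\int_G\|\one_xT\one_z\|\,\|\one_zT'\one_y\|\,dz .
\end{equation}
Hence $\CD$ is a unital algebra, by Lemma~\ref{lem:conv}. We say that $F\in L^2(Y;\C^r)$
\emph{decays} if $\|\one_xF\|\lesssim w(x)^{-a}$ for some $a>2$. For the same reason,
operators in $\CD$ preserve this property.

The following lemma adapts \cite[Theorem~4.3]{RVV}, and its proof, to these envelopes.

\begin{lemma}\label{lem:calculus}
For all $a>2$ and $C>0$ there is $\delta\in(0,1)$ with the following property. If $T$ has
envelope $Cw^{-a}$ and $\|T\|\le\delta$, then $\sum_{j\ge0}c_jT^j\in\CD$ for every bounded
sequence $(c_j)$.
\end{lemma}

\begin{proof}
Fix $2<b<a'<a$. We have $\min\{\delta,Cw^{-a}\}\le\delta'w^{-a'}$ with
$\delta'=\delta^{1-a'/a}C^{a'/a}$, so $T$ has envelope $\delta'w^{-a'}$. By \eqref{eq:product}
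and Lemma~\ref{lem:conv}, the power $T^j$, $j\ge1$, has envelope
$\vol(Q)(C_1\delta')^jw^{-b}$, where $C_1$ is independent of $T$ and $\delta$. It suffices to
choose $\delta$ so that $C_1\delta'<1$.
\end{proof}

\subsection{Parseval frames with many windows}

As a first application we record an equivariant form of the construction of tight frames in
\cite[Theorem~5.2]{RVV}.

\begin{proposition}\label{prop:many}
If $\Gamma\subset G$ is a uniform lattice, then $\Hpi$ has a Parseval frame \eqref{eq:system}
with finitely many localized windows.
\end{proposition}

\begin{proof}
Let $p_z$ be the projection onto $\C\,\pi(z)u$, and let $\delta>0$. Split a relatively compact
fundamental domain for $\Gamma\backslash G$ into Borel sets $\Omega_1,\dots,\Omega_m$, with
points $x_i\in\Omega_i$ such that $\|p_z-p_{x_i}\|\le\delta$ on $\Omega_i$. Put
$z^*=\gamma x_i$ for $z\in\gamma\Omega_i$. The frame operator of the windows
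$g_i=(d_\pi\vol\Omega_i)^{1/2}\pi(x_i)u$ satisfies $S-1=d_\pi\int_G(p_{z^*}-p_z)\,dz$ weakly.
By \ref{D:decay},
\[
  |\ip{(p_{z^*}-p_z)\pi(y)u}{\pi(x)u}|\le\min\big\{\delta,\ C\,w(x^{-1}z)^{-a}w(z^{-1}y)^{-a}\big\},
\]
with $C$ independent of $\delta$.

Let $\mathcal Vf=d_\pi^{1/2}\ip f{\pi(\cdot)u}$, which defines an isometry $\Hpi\to L^2(G)$.
Take a geometric mean of the two bounds and apply Lemma~\ref{lem:conv}. This shows that the
integral kernel of $T=\mathcal V(S-1)\mathcal V^*$ is $O(\delta^\eps w(x^{-1}y)^{-b})$ for
some $\eps>0$ and $b>2$. For small $\delta$, Lemma~\ref{lem:calculus} gives
$(1+T)^{-1/2}\in\CD$. Hence $\mathcal VS^{-1/2}g_i=(1+T)^{-1/2}\mathcal Vg_i$ decays. By
\eqref{eq:repro} and Lemma~\ref{lem:conv}, the windows $S^{-1/2}g_i$ are localized. They
generate a Parseval frame.
\end{proof}

\section{The density gap}\label{sec:gap}

\subsection{An indefinite tensor product}

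Let $(\tau,V)$ be the irreducible finite-dimensional representation of $\widetilde G$ with
highest weight $\rho$. By Weyl's formula,
$\ch V=\prod_{\alpha\in\Psi}(e^{\alpha/2}+e^{-\alpha/2})$. Give $V$ an inner product that is
invariant under the compact form $\mathfrak k+i\mathfrak p$. With respect to any Cartan
subalgebra, the weights of $V$ are signed half-sums of the positive roots. Hence
\begin{equation}\label{eq:tau}
  \|\tau(x)\|\le w(x).
\end{equation}

The involution $\theta$ fixes $\mathfrak t$, so $\theta=\mathrm{Ad}(t)$ for some
$t\in\exp\mathfrak t$. Let $J$ be the multiple of $\tau(t)$ that fixes the highest weight
vectors. For $I\subset\Psi$, it acts on the weight $\rho-\sum_{\alpha\in I}\alpha$ by the sign
$(-1)^{|I\cap\Psi_n|}$. Since $\tau(X)^*=-\tau(\theta X)=-J\tau(X)J$ for $X\in\mathfrak g$,
the Hermitian form $[v,v']=\ip{Jv}{v'}$ is $\widetilde G$-invariant. The eigenspaces $V_\pm$
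of $J$ are $K$-modules, and
\begin{equation}\label{eq:sigchar}
  \ch V_+-\ch V_-=\prod_{\alpha\in\Psi_c}(e^{\alpha/2}+e^{-\alpha/2})
                 \prod_{\beta\in\Psi_n}(e^{\beta/2}-e^{-\beta/2}).
\end{equation}
In particular, $\dim V_+=\dim V_-=2^{N-1}$.

On $\Hpi\otimes V$, the representation $\Pi=\pi\otimes\tau$ preserves the form
$[f\otimes v,f'\otimes v']=\ip f{f'}\,[v,v']$. Let $M=\Hpi^0\otimes V$. This is a finitely
generated admissible $(\mathfrak g,K)$-module, on which the form is nondegenerate.

\begin{lemma}\label{lem:split}
There is a decomposition $M=M_+\oplus M_-$ into $[\cdot,\cdot]$-orthogonal submodules such that
$\pm[\cdot,\cdot]$ is positive definite on $M_\pm$. The completions $\HH_\pm$ of $M_\pm$ are
finite direct sums of discrete series representations, and
\begin{equation}\label{eq:dims}
  \dim_\Gamma\HH_\pm=2^{N-1}\big(d_\pi\vol(G/\Gamma)\pm2^{-n}|\chi(\Gamma)|\dim E_\pi\big).
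\end{equation}
\end{lemma}

\begin{proof}
The proof is split into three steps.

\smallskip
\textbf{Step 1.} \emph{(The decomposition).}
By \ref{D:decay} and \eqref{eq:tau}, the matrix coefficients $[\xi,\Pi(\cdot)\eta]$ with
$\xi,\eta\in M$ are square-integrable. Their left derivatives are of the same form, so they
are smooth vectors of the left regular representation. If $\eta_1,\dots,\eta_r$ generate $M$,
then $\xi\mapsto([\xi,\Pi(\cdot)\eta_l])_l$ is an injective module map into
$L^2(\widetilde G)^r$. Thus $M$ has an invariant inner product $(\cdot,\cdot)$, and it is a
finite direct sum of irreducible unitarizable modules. These belong to the discrete series,
since $K$-finite matrix coefficients depend only on the $(\mathfrak g,K)$-module.

By admissibility, $[\xi,\eta]=(B\xi,\eta)$ for a symmetric invertible module endomorphism $B$.
The algebra of module endomorphisms is finite-dimensional, so $B$ is diagonalizable. Let
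$M_+$ and $M_-$ be the sums of its positive and of its negative eigenspaces.

\smallskip
\textbf{Step 2.} \emph{(The formal degrees).}
The decomposition $M=(\Hpi^0\otimes V_+)\oplus(\Hpi^0\otimes V_-)$ is also $K$-invariant, and
it also splits the form into a positive and a negative part. Sylvester's law of inertia,
applied to each $K$-isotypic component, gives $M_\pm\cong\Hpi^0\otimes V_\pm$ as $K$-modules.

Fix a sign, and let $\lambda_j$ be the parameters of the irreducible summands of $\HH_\pm$.
Multiplying by $\Sigma^+-\Sigma^-$ and using \ref{D:spin}, we get
$\sum_j\sgn(\varpi(\lambda_j))E_{\lambda_j}=E_\lambda\otimes V_\pm$. Put
$\mathrm{Alt}(\nu)=\sum_{s\in W_K}\det(s)e^{s\nu}$. By Weyl's formula for $\mathfrak k$ and the
$W_K$-invariance of $\ch V_\pm$,
\[
  \sum_j\sgn(\varpi(\lambda_j))\,\mathrm{Alt}(\lambda_j)=\sum_\mu\mathrm{Alt}(\lambda+\mu),
\]
where $\mu$ runs over the weights of $V_\pm$, with multiplicity. The linear functional
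$e^\nu\mapsto\varpi(\nu)$ maps $\mathrm{Alt}(\nu)$ to $|W_K|\varpi(\nu)$. Therefore
\begin{equation}\label{eq:sumdeg}
  \sum_j|\varpi(\lambda_j)|=P_\pm(\lambda),\qquad\text{where}\quad
  P_\pm(\nu)=\sum_\mu\varpi(\nu+\mu).
\end{equation}

\smallskip
\textbf{Step 3.} \emph{(Computing $P_\pm$).}
The polynomial $P_++P_-$ is $W$-skew, with leading part $2^N\varpi$. Every $W$-skew polynomial
is divisible by $\varpi$, so $P_++P_-=2^N\varpi$.

Let $e^\mu$ act on polynomials as translation by $\mu$. Then $P_+-P_-$ is obtained by applying
\eqref{eq:sigchar} to $\varpi$. It is $W_K$-skew and has degree at most $N-n=\deg\varpi_c$.
Hence $P_+-P_-=c\,\varpi_c$ for a constant $c$. To find $c$, apply
$\prod_{\alpha\in\Psi_c}(e^{\alpha/2}-e^{-\alpha/2})$ to both sides and evaluate at $0$. By the
denominator formula, the right side gives $c\,|W_K|$. On the left side we obtain
\[
  \prod_{\alpha\in\Psi_c}(e^{\alpha}-e^{-\alpha})
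  \prod_{\beta\in\Psi_n}(e^{\beta/2}-e^{-\beta/2})\,\varpi
  =2^{N-n}\prod_{\alpha\in\Psi}(e^{\alpha/2}-e^{-\alpha/2})\,\varpi=2^{N-n}|W| .
\]
The first equality holds because a product of $N$ difference operators acts on a polynomial of
degree $N$ as the product of the corresponding derivatives. The second is again the denominator
formula. Thus
\[
  P_\pm(\lambda)=2^{N-1}\big(\varpi(\lambda)\pm2^{-n}|W/W_K|\,\varpi_c(\lambda)\big).
\]
Now \eqref{eq:dims} follows from \eqref{eq:sumdeg}, \eqref{eq:euler}, \ref{D:par} and
\ref{D:dim}.
\end{proof}

Let $\sigma$ be the unitary representation on $\HH=\HH_+\oplus\HH_-$. It has a central
character, and the form extends to a bounded invariant form on $\HH$. The norms of $\HH$ and of
$\Hpi\otimes V$ are different. The following lemma, which is the only place where localization
enters, passes from one space to the other.

\begin{lemma}\label{lem:transfer}
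The identity map of $M$ extends to a linear map $\iota:\Loc\otimes V\to\HH$ that preserves the
forms and intertwines $\Pi$ and $\sigma$. For each $\xi\in\Loc\otimes V$, the orbit
$\sigma(\Gamma)\iota\xi$ is a Bessel sequence.
\end{lemma}

\begin{proof}
For $g\in\Loc$ put $\phi_g(x)=d_\pi\ip g{\pi(x)u}$, and define
\[
  \iota(g\otimes v)=\int_G\phi_g(x)\,\sigma(x)\big(u\otimes\tau(x)^{-1}v\big)\,dx .
\]
Expand $\tau(x)^{-1}v$ in a basis of $V$. By \eqref{eq:loc} and \eqref{eq:tau}, the integral
becomes a finite sum of integrals as in Lemma~\ref{lem:bessel}. This proves convergence and the
Bessel property.

The representations $\sigma$ and $\Pi$ have the same matrix coefficients on $M$. So for
$\eta\in M$ and $y\in\widetilde G$, formula \eqref{eq:repro} gives
\begin{equation}\label{eq:iota}
  [\iota(g\otimes v),\sigma(y)\eta]=\int_G\phi_g(x)\,[\pi(x)u\otimes v,\Pi(y)\eta]\,dx
  =[g\otimes v,\Pi(y)\eta].
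\end{equation}
Since $M$ is dense in $\HH$, it follows that $\iota$ is equivariant and is the identity on $M$.
Finally, for $\xi\in\Loc\otimes V$, the identities \eqref{eq:iota} and \eqref{eq:repro} yield
\[
  [\iota\xi,\iota(g\otimes v)]=\int_G\overline{\phi_g(x)}\,[\xi,\pi(x)u\otimes v]\,dx
  =[\xi,g\otimes v].\qedhere
\]
\end{proof}

\subsection{Comparison of positive parts}

By an \emph{indefinite $\Gamma$-space} we mean an orthogonal sum $\KK=\KK_+\oplus\KK_-$ of two
representations as in \ref{D:dim}, of finite von Neumann dimension, equipped with the form
$[\zeta,\zeta]=\|\zeta_+\|^2-\|\zeta_-\|^2$.

\begin{lemma}\label{lem:krein}
Let $T:\KK\to\KK'$ be a bounded equivariant map between indefinite $\Gamma$-spaces that
preserves the forms. Then $\dim_\Gamma\KK_+\le\dim_\Gamma\KK'_+$. The inequality is strict if
there is $y\in\KK'$ with $[y,y]>0$ and $[T\zeta,y]=0$ for all $\zeta\in\KK$.
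\end{lemma}

\begin{proof}
For $\zeta\in\KK_+$ we have $\|\zeta\|^2=[T\zeta,T\zeta]\le\|(T\zeta)_+\|^2$. Thus
$\zeta\mapsto(T\zeta)_+$ is an isomorphism of $\KK_+$ onto a closed invariant subspace of
$\KK'_+$, which proves the inequality. If equality holds, this subspace is all of $\KK'_+$.
Given $y$ as in the statement, we could then choose $\zeta\in\KK_+$ with $y-T\zeta\in\KK'_-$.
This is impossible, because $[y-T\zeta,y-T\zeta]=[y,y]+\|\zeta\|^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Choose a basis $(v_l)$ of $V$ with $[v_l,v_{l'}]=\epsilon_l\delta_{l,l'}$, where
$\epsilon_l=\pm1$. Let $\KK$ be the space of square-summable sequences $(c_{\gamma,i,l})$,
with the form $\sum\epsilon_l|c_{\gamma,i,l}|^2$. With the twisted regular representation for
the cocycle of $\sigma$, it is an indefinite $\Gamma$-space, and
$\dim_\Gamma\KK_\pm=2^{N-1}m$. By Lemma~\ref{lem:transfer}, the coefficient operator
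\[
  \mathcal C:\HH\to\KK,\qquad
  (\mathcal C\zeta)_{\gamma,i,l}=[\zeta,\sigma(\gamma)\iota(g_i\otimes v_l)],
\]
is bounded and equivariant. For $\zeta=\iota(f\otimes v)$ its entries are
$\ip f{\pi(\gamma)g_i}\,[v,\tau(\gamma)v_l]$. For each $\gamma$, the basis
$(\tau(\gamma)v_l)_l$ has the same Gram matrix for $[\cdot,\cdot]$ as $(v_l)_l$. Summing first
over $l$, we therefore obtain
\begin{equation}\label{eq:key}
  [\mathcal C\iota(f\otimes v),\mathcal C\iota(f'\otimes v')]=\ip{Sf}{f'}\,[v,v'],
  \qquad f,f'\in\Loc,\quad v,v'\in V .
\end{equation}

(i) If $S=1$, then $\mathcal C$ preserves the forms, by \eqref{eq:key} and the density of $M$.
Lemma~\ref{lem:krein} and \eqref{eq:dims} give the asserted inequality in its non-strict form.
In particular $m\ne\dim_\Gamma\Hpi$, so \eqref{eq:system} is not an orthonormal basis. Hence
$\|g_i\|<1$ for some $i$.

Choose $l$ with $\epsilon_l=1$, and let $\delta\in\KK$ be the standard basis vector at
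$(e,i,l)$. Put $y=\delta-\mathcal C\iota(g_i\otimes v_l)$. Since
$[\mathcal C\zeta,\delta]=[\zeta,\iota(g_i\otimes v_l)]$, we have $[\mathcal C\zeta,y]=0$ for
all $\zeta$. Also $[y,y]=1-\|g_i\|^2>0$. So the inequality is strict.

(ii) Let $T:\KK\to\HH$ be the adjoint of $\mathcal C$ with respect to the forms. It maps the
standard basis vectors to the vectors
$\epsilon_l\,\iota(\pi(\gamma)g_i\otimes\tau(\gamma)v_l)$. If \eqref{eq:system} is orthonormal,
then $T$ preserves the forms. Apply Lemma~\ref{lem:krein} with the signs of both forms
reversed. This gives $2^{N-1}m\le\dim_\Gamma\HH_-$, which is the non-strict inequality.

In particular \eqref{eq:system} is incomplete, so $\ip{Sf}f<\|f\|^2$ for some $f\in\Hpi^0$.
Let $\zeta=f\otimes v$ with $[v,v]=-1$, and put $y=\zeta-T\mathcal C\zeta$. Then $[Tc,y]=0$ for
all $c\in\KK$, and $[y,y]=\ip{Sf}f-\|f\|^2<0$ by \eqref{eq:key}. So this inequality is strict
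as well.
\end{proof}

\section{Integrable windows on the disk}\label{sec:nec}

In this section and the next, $G=\PSL(2,\R)$. For every real $\kappa$, formula
\eqref{eq:action} defines an action $\pi_\kappa$ of the universal cover of $G$ on functions on
$\D$. We fix a lift of each element of $\Gamma$. We have $w(x)=e^{\dist(0,x(0))/2}$ and
$\omega(z)\asymp e^{-\dist(0,z)}$. The hyperbolic Laplacian $\Delta=\omega^2\partial\bar\partial$
satisfies $\Delta\log\omega=-1$.

We recall some standard properties of Bergman spaces \cite{HKZ}. For $k>2$, the function
$u=\omega^{k/2}$ lies in $A^1_k$, its translates span a dense subspace of $A^1_k$, and
\begin{equation}\label{eq:kernel}
  |\ip F{\pi_k(x)u}|=\frac{4\pi}{k-1}\,|F(x(0))|,\qquad F\in A^\infty_k .
\end{equation}
Every orthonormal basis $(F_j)$ of $A^2_k$ satisfies $\sum_j|F_j(z)|^2=(k-1)/4\pi$. For
$F\in A^p_k$, the value $|F(z)|$ is at most a constant times the integral of $|F|$ over the
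hyperbolic unit ball about $z$. In particular, $\sum_{\gamma\in\Gamma}|g(\gamma z)|$ converges
locally uniformly if $g\in A^1_k$.

\subsection{Automorphic forms with prescribed zeros}

Let $X$ be the compact Riemann surface obtained from $\Gamma\backslash\D$ by filling in the
cusps. By a \emph{form of weight $\kappa$} we mean a function $F=\omega^{\kappa/2}f$, with $f$
holomorphic, such that $|F|$ is $\Gamma$-invariant. Then $\pi_\kappa(\gamma)F=\nu_F(\gamma)F$
for a unitary character $\nu_F$ of the preimage of $\Gamma$ in the universal cover. We stress
that the character is not prescribed.

\begin{lemma}\label{lem:forms}
Let $p_1,\dots,p_d\in\Gamma\backslash\D$ be non-elliptic points and let
$\kappa=2d/|\chi(\Gamma)|$. There is a form $F$ of weight $\kappa$ with zero divisor
$p_1+\dots+p_d$. In the standard upper half-plane coordinate $x+iy$ at each cusp,
$|F|\asymp y^{\kappa/2}$ as $y\to\infty$.
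\end{lemma}

\begin{proof}
The signed measure $2\pi\sum_j\delta_{p_j}-\frac\kappa2\,dA$ on $X$ has total mass zero, so it
is the Laplacian of a real function $h$. Lift $h$ to $\D$. The Laplacian of
$h-\frac\kappa2\log\omega$ consists of masses $2\pi$ at the points above the $p_j$. Hence this
function equals $\log|f|$ for a holomorphic $f$, and $F=\omega^{\kappa/2}f$ has modulus $e^h$.
Near a cusp, $h-\frac\kappa2\log y$ extends harmonically across the filled-in point.
\end{proof}

We also need the Chern classes of the Picard bundle; see \cite{Ma} and
\cite[Chapter~VII, \S4]{ACGH}. Let $X$ have genus $q$, and let $L$ be a holomorphic line bundle
of degree $e>2q-2$. For $\nu$ in the torus $\mathcal J$ of unitary characters of $\pi_1(X)$,
let $N_\nu$ be the associated flat line bundle. The spaces $H^0(X,L\otimes N_\nu)$, realized on
the universal cover of $X$, form a vector bundle $\mathcal E$ over $\mathcal J$ with
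\begin{equation}\label{eq:picard}
  \operatorname{rank}\mathcal E=e+1-q,\qquad c_q(\mathcal E)\ne0 .
\end{equation}
Indeed, $\mathcal J$ is the Jacobian of $X$, and the family $(L\otimes N_\nu)_\nu$ is the
Poincar\'e bundle, normalized to be trivial along $\{\mathrm{point}\}\times\mathcal J$. The
cited result states that $c(\mathcal E)=e^{-\Theta}$, where $\Theta$ is the class of the theta
divisor, and $\int_{\mathcal J}\Theta^q=q!$.

\subsection{The obstructions}

\begin{proposition}\label{prop:obstruction}
Let $\Gamma$ be a lattice, let $k>2$ and let $g_1,\dots,g_m\in A^1_k$.
\begin{enumerate}[label=(\roman*)]
\item If $\Gamma$ is uniform and $m\le\frac k2|\chi(\Gamma)|$, then some nonzero
$F\in A^\infty_k$ satisfies $\ip F{\pi_k(\gamma)g_i}=0$ for all $\gamma$ and $i$.
\item If $m\ge\frac{k-2}2|\chi(\Gamma)|$, then
$\sum_{\gamma,i}c_{\gamma,i}\,\pi_k(\gamma)g_i=0$ for some bounded sequence $c\ne0$.
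\end{enumerate}
\end{proposition}

\begin{proof}
In the first two steps we assume that $\Gamma$ is torsion-free and that
$d=\frac k2|\chi(\Gamma)|$ is an integer.

\smallskip
\textbf{Step 1.} \emph{(Proof of (i)).}
For $p\in X$, let $F_p$ be a form of weight $2/|\chi(\Gamma)|$ with divisor $p$. It is unique
up to a constant factor, since harmonic functions on $X$ are constant. Suppose that $p_j\to p$
and $\sup|F_{p_j}|=1$. By the theorems of Montel and Hurwitz, every subsequence of $(F_{p_j})$
has a further subsequence that converges locally uniformly to a nonzero multiple of $F_p$.
Thus the lines $\C F_p$ form a line bundle $\mathcal L$ over $X$. Local trivializations are
given by evaluation at a point not lying above $p$.

Let $z_0\in\D$ lie above $p_0\in X$. Evaluation at $z_0$ is a continuous section of
$\mathcal L^*$ that vanishes only at $p_0$. For $p$ near $p_0$, with lift $z_p$ near $z_0$, a
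continuous local frame of $\mathcal L$ has the form $F_p(z)=(z-z_p)b_p(z)$, where $b_p(z_0)$ is
continuous and nonzero. So the zero has index $\pm1$, and $\deg\mathcal L^*=\pm1$.

On $X^d$, consider the line bundle
$\mathcal M=\mathcal L^*\boxtimes\dots\boxtimes\mathcal L^*$. Then
$\int c_1(\mathcal M)^d=\pm d!$. Since $m\le d$, the Euler class $c_1(\mathcal M)^m$ of
$\mathcal M^{\oplus m}$ is nonzero. By dominated convergence,
\[
  F_{p_1}\otimes\dots\otimes F_{p_d}\longmapsto\big(\ip{F_{p_1}\cdots F_{p_d}}{g_i}\big)_{i=1}^m
\]
is a continuous section of $\mathcal M^{\oplus m}$, so it vanishes at some point. At that
point, $F=F_{p_1}\cdots F_{p_d}$ is a nonzero bounded form of weight $k$ that annihilates all
$g_i$. Since $\pi_k(\gamma)F$ is a multiple of $F$, it annihilates their orbits.

\smallskip
\textbf{Step 2.} \emph{(Proof of (ii)).}
Let $F$ be as in Lemma~\ref{lem:forms}, with $\kappa=k$. Let $Z$ be the divisor of the cusps,
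so that $|\chi(\Gamma)|=2q-2+\deg Z$. The line bundle $L=\mathcal O(p_1+\dots+p_d-Z)$ has degree
$e=d-\deg Z$, and $e>2q-2$ because $k>2$. Regard $\nu\in\mathcal J$ as a character of $\Gamma$
that is trivial on parabolic elements, and form the Poincar\'e series
\[
  \vartheta_{i,\nu}=\sum_{\gamma\in\Gamma}\overline{\nu_F(\gamma)}\,\nu(\gamma)\,\pi_k(\gamma)g_i .
\]

The quotient $s_{i,\nu}=\vartheta_{i,\nu}/F$ is meromorphic, with poles bounded by
$p_1+\dots+p_d$, and $s_{i,\nu}(\gamma z)=\nu(\gamma)s_{i,\nu}(z)$. The function
$|\vartheta_{i,\nu}|$ is integrable on $\Gamma\backslash\D$. Hence
$\iint|s_{i,\nu}|\,y^{k/2-2}\,dx\,dy<\infty$ in each cusp. As $k>2$, all Fourier coefficients
of $s_{i,\nu}$ of nonpositive index vanish there. Thus $s_{i,\nu}\in H^0(X,L\otimes N_\nu)$.
These functions depend continuously on $\nu$, so they define $m$ continuous sections of
$\mathcal E$.

If the sections were everywhere linearly independent, $\mathcal E$ would have the Chern classes
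of a bundle of rank $e+1-q-m$. By \eqref{eq:picard}, this would force
\[
  m\le e+1-2q=d-|\chi(\Gamma)|-1,
\]
contrary to the hypothesis. So $\sum_ia_i\vartheta_{i,\nu}=0$ for some $\nu$ and some nonzero
$(a_i)$. This is the required relation.

\smallskip
\textbf{Step 3.} \emph{(The general case).}
Choose torsion-free subgroups $\Gamma_j\subset\Gamma$ of finite index $I_j\to\infty$. Put
\[
  d_j=\big\lceil\tfrac k2|\chi(\Gamma_j)|\big\rceil,\qquad
  k_j=\frac{2d_j}{|\chi(\Gamma_j)|},\qquad
  g_i^{(j)}=\omega^{(k_j-k)/2}g_i .
\]
Then $k_j\ge k$, $k_j\to k$, and $g_i^{(j)}\in A^1_{k_j}$ with $|g_i^{(j)}|\le|g_i|$. Up to
unimodular factors, the $\Gamma$-orbits of the $g_i^{(j)}$ are the $\Gamma_j$-orbits of $mI_j$
functions. In case (i) we have $mI_j\le d_j$. In case (ii) we have
$mI_j\ge d_j-|\chi(\Gamma_j)|$, since $mI_j$ and $\chi(\Gamma_j)$ are integers. So Step~1,
respectively Step~2, applies to $\Gamma_j$ and $k_j$.

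In case (i) we obtain functions $F_j\in A^\infty_{k_j}$ with $\max|F_j|=1$ that annihilate all
$\pi_{k_j}(\gamma)g_i^{(j)}$. After a translation by an element of $\Gamma$, the maximum is
attained in a fixed compact set. A subsequence converges locally uniformly to a nonzero
$F\in A^\infty_k$.

In case (ii) we obtain relations with coefficients $c^{(j)}$ such that
$\max|c^{(j)}_{\gamma,i}|=1$. After a translation, the maximum is attained at $\gamma=e$. A
subsequence converges pointwise to a bounded sequence $c\ne0$.

In both cases the required identities pass to the limit by dominated convergence.
\end{proof}

\section{Localized Parseval frames and orthonormal sequences}\label{sec:suf}

\subsection{Raising and lowering operators}

For $\kappa\in\R$, let
\[
  L_\kappa=\omega^{1+\kappa/2}\,\bar\partial\,\omega^{-\kappa/2}=\omega\bar\partial+\tfrac\kappa2z,
  \qquad R_\kappa=\omega\partial-\tfrac\kappa2\bar z .
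\]
These operators intertwine $\pi_\kappa$ with $\pi_{\kappa-2}$ and with $\pi_{\kappa+2}$,
respectively. On $L^2(\D,dA)$ they satisfy
\begin{equation}\label{eq:LR}
  L_\kappa^*=-R_{\kappa-2},\qquad \overline{L_\kappa F}=R_{-\kappa}\overline F,\qquad
  L_{\kappa+\kappa'}(FF')=F'L_\kappa F+FL_{\kappa'}F' .
\end{equation}
The $L^2$-kernel of $L_k$ is $A^2_k$, and that of $R_{-k}$ is $\overline{A^2_k}$. The metric is
complete and the symbols are bounded, so the minimal and maximal closed extensions of these
operators agree.

A \emph{magnetic operator with potential $\Phi$} is an operator $\nabla^*\nabla+\Phi$, where
$\nabla$ is a smooth unitary connection on the trivial line bundle and $\Phi$ is smooth and
real. The following identities are verified in the appendix.

\begin{lemma}\label{lem:bochner}
The operators $R_\kappa^*R_\kappa$ and $L_{-\kappa}^*L_{-\kappa}$ are magnetic operators with
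potential $\kappa/2$. If $\psi$ is smooth and real and $\Dir=e^{-\psi}L_ke^{\psi}$, then
$\Dir\Dir^*$ is a magnetic operator with potential $\frac{k-2}2+\Delta\psi$.
\end{lemma}

Let $\Phi\ge\mu>0$, and write $\mu=s(s-1)$ with $s>1$. The diamagnetic inequality
\cite[Chapter~VII]{Gu} states that the Friedrichs extension satisfies
$|(\nabla^*\nabla+\Phi)^{-1}v|\le(-\Delta+\mu)^{-1}|v|$. With the bound for the Green function
of the hyperbolic plane \cite[Lemma~1.7]{Iw}, this gives
\begin{equation}\label{eq:kato}
  |(\nabla^*\nabla+\Phi)^{-1}v(z)|\le C_\mu\int_\D e^{-s\dist(z,z')}
  \Big(1+\log^+\frac1{\dist(z,z')}\Big)|v(z')|\,dA(z').
\end{equation}
The constant does not depend on $\nabla$ or $\Phi$. The decay corresponds to the envelope
$w^{-2s}$, and $2s>2$.

\subsection{A deformation principle}

Fix points $z_1,\dots,z_m\in\D$ with trivial stabilizers, in distinct $\Gamma$-orbits. Fix small
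disks $U_i$ centered at the $z_i$ whose translates $\gamma U_i$ have pairwise disjoint closures.
Let $\Gamma$ act projectively on two copies of $L^2(\D;\C^r)$ by diagonal operators, whose
entries are unimodular multiples of operators $\pi_\kappa(\gamma)$. We consider equivariant
operators between these copies of the form
\[
  \Dir_t=\Dir_0+B_t,\qquad t\ge0 .
\]
Here $\Dir_0$ is diagonal, with entries of the form $L_\kappa$ or $R_\kappa$. The $B_t$ are
smooth bounded matrix functions, continuous in $t$ for the supremum norm, and $B_0=0$.

\begin{proposition}\label{prop:deform}
Suppose that the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item There is $\mu>0$ such that, for all $t$, the operator $\Dir_t\Dir_t^*$ is diagonal and
its entries are magnetic operators with potentials at least $\mu$.
\item For large $t$ there are $e_{i,t}\in C_c^\infty(U_i;\C^r)$ with $\|e_{i,t}\|_{L^2}=1$ and
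$\|\Dir_te_{i,t}\|_{L^{4/3}}\to0$ as $t\to\infty$.
\end{enumerate}
Then $\ker\Dir_0$ contains $m$ functions that decay in the sense of Section~\ref{sec:CD} and
whose $\Gamma$-orbits together form an orthonormal sequence.
\end{proposition}

\begin{proof}
Let $\mathcal G_t=(\Dir_t\Dir_t^*)^{-1}$. The orthogonal projection onto $\ker\Dir_t$ is given
on the domain of $\Dir_t$ by $P_t=1-\Dir_t^*\mathcal G_t\Dir_t$. All operators below are
equivariant, and the implied constants do not depend on $t$.

\smallskip
\textbf{Step 1.} \emph{(A common envelope for the $P_t$).}
Let $O$ be a hyperbolic ball of radius $1$, and let $2O$ be the concentric ball of radius $2$.
Choose a real $\eta\in C_c^\infty(2O)$ that equals $1$ on $O$, with a gradient bound independent
of $O$. If $v\in L^2$ vanishes on $2O$ and $f=\mathcal G_tv$, then
\[
  0=\ip v{\eta^2f}=\|\eta\Dir_t^*f\|^2+2\ip{\eta\Dir_t^*f}{(\Dir_t^*\eta-\eta\Dir_t^*)f}.
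\]
The commutator is a bounded multiplication operator that is supported in $2O$ and does not
depend on $t$. Hence
\begin{equation}\label{eq:cacc}
  \|\one_O\Dir_t^*\mathcal G_tv\|\lesssim\|\one_{2O}\mathcal G_tv\|.
\end{equation}

Let $O'$ be another unit ball with $\dist(O,O')\ge3$, and let $F\in C_c^\infty(O';\C^r)$. Using
\eqref{eq:cacc}, duality, \eqref{eq:cacc} again, and finally \eqref{eq:kato}, we find
\begin{align*}
  \|\one_OP_tF\|&\lesssim\|\one_{2O}\mathcal G_t\Dir_tF\|
  \le\|\one_{O'}\Dir_t^*\mathcal G_t\one_{2O}\|\,\|F\|\\
  &\lesssim\|\one_{2O'}\mathcal G_t\one_{2O}\|\,\|F\|\lesssim e^{-s\dist(O,O')}\|F\|.
\end{align*}
For nearby balls we use $\|P_t\|\le1$. Thus all $P_t$ have a common envelope $Cw^{-2s}$.

\smallskip
\textbf{Step 2.} \emph{(Transport along the path).}
The projection $1-P_t$ has the same range as $\Dir_t^*$, and
$\|\Dir_t^*f\|\ge\mu^{1/2}\|f\|$. So the distance from $\Dir_t^*f$ to the range of
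$\Dir_{t'}^*$ is at most $\mu^{-1/2}\|B_t-B_{t'}\|_\infty\|\Dir_t^*f\|$. The same holds with
$t$ and $t'$ exchanged, and hence
\[
  \|P_t-P_{t'}\|\le\mu^{-1/2}\|B_t-B_{t'}\|_\infty .
\]
When this is small, the operator
\[
  \big(P_tP_{t'}+(1-P_t)(1-P_{t'})\big)\big(1-(P_t-P_{t'})^2\big)^{-1/2}
\]
is unitary and maps $\ker\Dir_{t'}$ onto $\ker\Dir_t$. It belongs to $\CD$, by Step~1 and
Lemma~\ref{lem:calculus} applied to $P_t-P_{t'}$. Composing finitely many such operators, we
obtain for each $t$ a unitary $\mathcal U_t\in\CD$ that maps $\ker\Dir_t$ onto $\ker\Dir_0$.

\smallskip
\textbf{Step 3.} \emph{(Orthonormalization for large $t$).}
The translates $\gamma e_{i,t}$ have disjoint supports, so they are orthonormal. Let $E_t$ be
the projection onto their closed span, and let $T_t=E_t(1-P_t)E_t$. Put
$\eps_t=\max_i\|\Dir_te_{i,t}\|_{L^{4/3}}^2$. The kernel in \eqref{eq:kato} is locally in
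$L^4$, so H\"older's inequality gives
\[
  |\ip{T_t\gamma e_{i,t}}{\gamma'e_{j,t}}|
  =|\ip{\mathcal G_t\Dir_t\gamma e_{i,t}}{\Dir_t\gamma'e_{j,t}}|
  \lesssim\eps_t\,e^{-s\dist(\gamma z_i,\gamma'z_j)} .
\]
The points $\gamma z_i$ form a separated set, and $s>1$. Hence $T_t$ has envelope
$C\eps_tw^{-2s}$, and $\|T_t\|\lesssim\eps_t$ by Schur's test.

By (b) and Lemma~\ref{lem:calculus}, $(1-T_t)^{-1/2}\in\CD$ for some large $t$. Since
$E_tP_tE_t=E_t-T_t$, the operator $P_t(1-T_t)^{-1/2}$ is isometric on the range of $E_t$. The
functions $\mathcal U_tP_t(1-T_t)^{-1/2}e_{i,t}$ therefore have the required properties.
\end{proof}

\subsection{Parseval frames}

\begin{proposition}\label{prop:parseval}
Let $\Gamma$ be a uniform lattice, let $k>2$ and let $m>\frac k2|\chi(\Gamma)|$. Then $A^2_k$
has a Parseval frame \eqref{eq:system} with $m$ localized windows.
\end{proposition}

\begin{proof}
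Put $\kappa=2m/|\chi(\Gamma)|$ and $k'=\kappa+2-k$. The hypothesis says that $k'>2$. We
construct an orthonormal basis of $A^2_k\oplus\overline{A^2_{k'}}$.

By Lemma~\ref{lem:forms}, there is a bounded form $\varphi$ of weight $\kappa$ with simple zeros
exactly at the points $\gamma z_i$. Define
\[
  \Dir_t=\begin{pmatrix}L_k&t\varphi\\ t\overline\varphi&R_{-k'}\end{pmatrix},
  \qquad\text{so that}\qquad
  \Dir_t^*=\begin{pmatrix}-R_{k-2}&t\varphi\\ t\overline\varphi&-L_{2-k'}\end{pmatrix}.
\]
The operator $\Dir_t$ intertwines the actions $\pi_k\oplus\nu_\varphi\pi_{-k'}$ and
$\pi_{k-2}\oplus\nu_\varphi\pi_{2-k'}$ of $\Gamma$. Since $\kappa-k'=k-2$, all four summands
have the same cocycle.

\smallskip
\textbf{Step 1.} \emph{(Condition (a)).}
We have $L_\kappa\varphi=0$. By \eqref{eq:LR}, this gives the operator identities
$L_k\varphi=\varphi L_{2-k'}$ and $R_{-k'}\overline\varphi=\overline\varphi R_{k-2}$. So the
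off-diagonal entries of $\Dir_t\Dir_t^*$ cancel, and
\[
  \Dir_t\Dir_t^*=\begin{pmatrix}R_{k-2}^*R_{k-2}+t^2|\varphi|^2&0\\
  0&L_{2-k'}^*L_{2-k'}+t^2|\varphi|^2\end{pmatrix}.
\]
By Lemma~\ref{lem:bochner}, condition (a) holds with $\mu=\frac12\min\{k-2,k'-2\}>0$.

\smallskip
\textbf{Step 2.} \emph{(Condition (b)).}
By $G$-covariance we may assume that $z_i=0$. Write $\varphi(z)=az+O(|z|^2)$, with $a\ne0$, and
let
\[
  f_t(z)=e^{-t|a||z|^2}\,\big(1,\ |a|/a\big).
\]
In $\Dir_tf_t$ the terms of order $t|z|$ cancel, which leaves
\[
  |\Dir_tf_t(z)|\lesssim(|z|+t|z|^2)\,e^{-t|a||z|^2},\qquad z\in U_i .
\]
Let $\eta\in C_c^\infty(U_i)$ equal $1$ near $0$. Then $\|\eta f_t\|_{L^2}\asymp t^{-1/2}$ and
$\|\Dir_t(\eta f_t)\|_{L^{4/3}}\lesssim t^{-3/4}$. So the normalized functions $\eta f_t$
satisfy (b).

\smallskip
\textbf{Step 3.} \emph{(Completeness).}
Proposition~\ref{prop:deform} provides decaying pairs $(g_i,g_i')$, $1\le i\le m$, in
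$\ker\Dir_0=A^2_k\oplus\overline{A^2_{k'}}$, whose orbits are orthonormal. Extend these orbits
to an orthonormal basis of $\ker\Dir_0$. The sum of the squared moduli of all basis elements is
the constant
\[
  \frac{k-1}{4\pi}+\frac{k'-1}{4\pi}=\frac\kappa{4\pi},
\]
whose integral over a fundamental domain is $\kappa|\chi(\Gamma)|/2=m$. Each of the $m$ orbits
contributes $1$ to this integral. Hence the orbits already form a basis.

Projecting onto $A^2_k$, we see that $g_1,\dots,g_m$ generate a Parseval frame. By the sub-mean
value inequality, their decay implies that they are localized.
\end{proof}

\subsection{Orthonormal sequences}

\begin{proposition}\label{prop:ons}
Let $\Gamma$ be a lattice, let $k>2$ and let $m<\frac{k-2}2|\chi(\Gamma)|$. Then $A^2_k$
contains an orthonormal sequence \eqref{eq:system} with $m$ localized windows.
\end{proposition}

\begin{proof}
The area of $\Gamma\backslash\D$ is $2\pi|\chi(\Gamma)|$. By hypothesis, there is therefore a
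smooth function $\beta\ge0$ on $\Gamma\backslash\D$, with compact support avoiding the elliptic
points, such that
\[
  \int\beta\,dA=2\pi m\qquad\text{and}\qquad\mu:=\tfrac{k-2}2-\max\beta>0 .
\]
Let $h$ be a real function on $X$ whose Laplacian is the measure
$2\pi\sum_i\delta_{z_i}-\beta\,dA$, and lift it to $\D$. The function $e^{2h}$ is smooth on
$X$. On $\D$ it is thus smooth and bounded, with bounded hyperbolic gradient, and
$e^{2h}\asymp|z-z_i|^2$ on $U_i$. Set
\[
  \psi_t=\tfrac12\log(1+t^2e^{2h}),\qquad
  \Dir_t=e^{-\psi_t}L_ke^{\psi_t}=L_k+\omega\bar\partial\psi_t .
\]
This is an equivariant family of the kind considered above, with $r=1$.

The function $\psi_t$ is a convex function of $h$ with derivative in $[0,1]$. Hence
$\Delta\psi_t\ge-\beta$ away from the points $\gamma z_i$, and everywhere by continuity. So
condition (a) follows from Lemma~\ref{lem:bochner}.

For (b), let $\eta\in C_c^\infty(U_i)$ equal $1$ near $z_i$, and put
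$f_t=\eta\,e^{-\psi_t}\omega^{k/2}$. Then
$\Dir_tf_t=e^{-\psi_t}\omega^{1+k/2}\bar\partial\eta$ is supported in $U_i$ and is uniformly
$O(t^{-1})$. On the other hand, $\|f_t\|_{L^2}^2\asymp t^{-2}\log t$. So the normalized
functions $f_t$ satisfy (b). As $\ker\Dir_0=A^2_k$, Proposition~\ref{prop:deform} and the
sub-mean value inequality finish the proof.
\end{proof}

\subsection{Proofs of the theorems in the introduction}\label{sec:proofs}

Theorem~\ref{thm:gap} was proved in Section~\ref{sec:gap}. In both remaining theorems,
(ii) implies (iii) with $h_i=g_i$, because localized functions belong to $A^1_k$.

\begin{proof}[Proof of Theorem~\ref{thm:frames}]
Proposition~\ref{prop:parseval} shows that (i) implies (ii).

Assume (iii), and let $F=\pi_k(x)u$. By \eqref{eq:kernel}, the coefficients in the expansion
$F=\sum_{\gamma,i}\ip F{\pi_k(\gamma)h_i}\,\pi_k(\gamma)g_i$ are absolutely summable. So the
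series converges in $A^1_k$. These functions $F$ span a dense subspace, and (iv) follows.

Finally, by \eqref{eq:kernel}, a nonzero element of $A^\infty_k$ defines a nonzero bounded
functional on $A^1_k$. So (iv) implies (i), by Proposition~\ref{prop:obstruction}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ons}]
Proposition~\ref{prop:ons} shows that (i) implies (ii), and
Proposition~\ref{prop:obstruction}(ii) shows that (iv) implies (i).

Assume (iii). The orbit of $0$ is separated, so
\[
  \sum_\gamma|h_j(\gamma z)|\lesssim\sum_\gamma e^{-(1+\eps)\dist(z,\gamma^{-1}(0))}
\]
is bounded on $\D$. Hence $\sum_\gamma\int|\pi_k(\gamma)g_i|\,|h_j|\,dA<\infty$. A relation with
bounded coefficients can therefore be paired term by term with $\pi_k(\gamma')h_j$. This gives
$c_{\gamma',j}=0$ and proves (iv).
\end{proof}

\begin{remark}\label{rem:cusp}
By \eqref{eq:kernel}, a Parseval frame satisfies
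$\sum_{\gamma,i}|g_i(\gamma z)|^2=(k-1)/4\pi$. For localized windows, the left side tends to
zero as the distance from $z$ to the orbit of $0$ tends to infinity. So a non-uniform lattice
admits no Parseval frame with finitely many localized windows.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{The modular group}

For $\Gamma=\PSL(2,\mathbb Z)$ we have $|\chi(\Gamma)|=1/6$. By \eqref{eq:density}, an
orthonormal orbit in $A^2_k$ exists exactly when $k\ge13$. By Theorem~\ref{thm:ons}, it can be
generated by a localized function exactly when $k>14$.

\subsection{Surface groups}

Let $\Gamma\backslash\D$ be a closed surface of genus $q$, with $\Gamma$ torsion-free, and let
$k\ge3$ be an integer. Then $A^2_k$ has an orthonormal basis consisting of $(k-1)(q-1)$ orbits.
The least number of localized windows in a Parseval frame is $k(q-1)+1$. The largest number of
localized windows in an orthonormal sequence is $(k-2)(q-1)-1$. In either direction,
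localization costs exactly $q$ windows, whatever the weight.

\subsection{Bergman spaces on the ball}

Let $G=\mathrm{PU}(n,1)$, and let $\pi$ be the scalar holomorphic discrete series of integer
weight $k>2n$. It acts on the Bergman space of the unit ball of $\C^n$ with reproducing kernel
$(1-\ip z{z'})^{-k}$. Here $d_\pi=\binom{k-1}n$, $|W/W_K|=n+1$ and $\dim E_\pi=1$. By
Theorem~\ref{thm:gap}, localized windows generate neither a Parseval frame nor an orthonormal
sequence if
\[
  \bigg|\frac m{|\chi(\Gamma)|}-\frac1{n+1}\binom{k-1}n\bigg|\le2^{-n}.
\]

\appendix

\section{Postponed proofs}

\subsection{Envelopes}

\begin{proof}[Proof of Lemma~\ref{lem:conv}]
Harish-Chandra's spherical function $\Xi$ satisfies $w^{-1}\le\Xi\le C_\eps w^{-1+\eps}$ for
every $\eps>0$, and $\int_K\Xi(xky)\,dk=\Xi(x)\Xi(y)$; see \cite[Chapter~VII]{Kn}. Hence, for
every $a>1$,
\[
  \Xi*w^{-a}=c_a\,\Xi,\qquad\text{where}\quad c_a=\int_G\Xi\,w^{-a}\,dx<\infty .
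\]
Schur's test with the test function $\Xi$ gives the first claim.

For the second, choose $0<\eps<a-b$ and write $w^{-a}=w^{-(a-1-\eps)}w^{-1-\eps}$. By
submultiplicativity, and since $w^{-1-\eps}\le\Xi$,
\[
  (w^{-a})^{*j}\le w^{-(a-1-\eps)}\,(w^{-1-\eps})^{*j}
  \le c_{1+\eps}^{\,j-1}\,w^{-(a-1-\eps)}\,\Xi\lesssim c_{1+\eps}^{\,j-1}\,w^{-b}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bessel}]
For $\zeta\in\HH_\sigma$, the function $F=|\ip\zeta{\sigma(\cdot)\eta}|$ satisfies
$\|F\|_{L^2}\lesssim\|\zeta\|$, by the orthogonality relations. Since $\phi\in L^2(G)$, the
integral converges weakly, and $|\ip\zeta{\sigma(\gamma)h}|\lesssim(F*w^{-a})(\gamma)$.

Let $U$ be a compact unit neighborhood whose translates $\gamma U$ are disjoint. By
submultiplicativity, $(F*w^{-a})(\gamma)\lesssim(F*w^{-a})(\gamma y)$ for $y\in U$. Integrating
over $U$ and using Lemma~\ref{lem:conv}, we obtain
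\[
  \sum_{\gamma\in\Gamma}|\ip\zeta{\sigma(\gamma)h}|^2\lesssim\|F*w^{-a}\|_{L^2}^2
  \lesssim\|\zeta\|^2 .\qedhere
\]
\end{proof}

\subsection{Magnetic operators}

\begin{proof}[Proof of Lemma~\ref{lem:bochner}]
For a smooth real function $\phi$, let $\nabla$ be the unitary connection with components
$\nabla'=\partial-\partial\phi$ and $\nabla''=\bar\partial+\bar\partial\phi$. Then
$\nabla'\nabla''-\nabla''\nabla'=2\partial\bar\partial\phi$. For $f\in C_c^\infty(\D)$,
integration by parts gives
\begin{align*}
  \int|\omega\nabla'f|^2\,dA
  &=\int\big(2|\nabla'f|^2+2|\nabla''f|^2+4(\partial\bar\partial\phi)|f|^2\big)\,dx\,dy\\
  &=\int\big(|\nabla f|^2+(\Delta\phi)|f|^2\big)\,dA,
\end{align*}
where $|\nabla f|$ is the hyperbolic norm. Thus
$(\omega\nabla')^*(\omega\nabla')=\nabla^*\nabla+\Delta\phi$.

For $\phi=-\frac\kappa2\log\omega$ we have $\omega\nabla'=R_\kappa$ and $\Delta\phi=\kappa/2$.
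The claim for $L_{-\kappa}$ follows by complex conjugation. For
$\phi=\psi-\frac{k-2}2\log\omega$ we have $\omega\nabla'=e^{\psi}R_{k-2}e^{-\psi}=-\Dir^*$,
which gives the last claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ab} L.~D. Abreu, \emph{A computable wandering and tracelike vector for modular orbits
in the Bergman space}, arXiv:2609.30014.

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~A. Griffiths and J.~Harris, \emph{Geometry of
algebraic curves, Vol.~I}, Springer, 1985.

\bibitem{AS} M.~Atiyah and W.~Schmid, \emph{A geometric construction of the discrete series for
semisimple Lie groups}, Invent. Math. 42 (1977), 1--62.

\bibitem{BEV} E.~B\'edos, U.~Enstad and J.~T. van Velthoven, \emph{Smooth lattice orbits of
nilpotent groups and strict comparison of projections}, J. Funct. Anal. 283 (2022), 109572.

\bibitem{Be} B.~Bekka, \emph{Square integrable representations, von Neumann algebras and an
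application to Gabor analysis}, J. Fourier Anal. Appl. 10 (2004), 325--349.

\bibitem{BO} B.~Berndtsson and J.~Ortega-Cerd\`a, \emph{On interpolation and sampling in Hilbert
spaces of analytic functions}, J. Reine Angew. Math. 464 (1995), 109--128.

\bibitem{En1} U.~Enstad, \emph{The Balian--Low theorem for locally compact abelian groups and
vector bundles}, J. Math. Pures Appl. 139 (2020), 143--176.

\bibitem{En2} U.~Enstad, \emph{The density theorem for projective representations via twisted
group von Neumann algebras}, J. Math. Anal. Appl. 511 (2022), 126072.

\bibitem{EV} U.~Enstad and J.~T. van Velthoven, \emph{A Balian--Low theorem for nilpotent Lie
groups}, arXiv:2610.03200.

\bibitem{FG} H.~G. Feichtinger and K.~Gr\"ochenig, \emph{Banach spaces related to integrable
group representations and their atomic decompositions, I}, J. Funct. Anal. 86 (1989), 307--340.

\bibitem{GL} K.~Gr\"ochenig and M.~Leinert, \emph{Wiener's lemma for twisted convolution and
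Gabor frames}, J. Amer. Math. Soc. 17 (2004), 1--18.

\bibitem{GRRV} K.~Gr\"ochenig, J.~L. Romero, D.~Rottensteiner and J.~T. van Velthoven,
\emph{Balian--Low type theorems on homogeneous groups}, Anal. Math. 46 (2020), 483--515.

\bibitem{Gr} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and
higher signatures}, in: Functional analysis on the eve of the 21st century, Vol.~II,
Birkh\"auser, 1996, 1--213.

\bibitem{Gu} B.~G\"uneysu, \emph{Covariant Schr\"odinger semigroups on Riemannian manifolds},
Birkh\"auser, 2017.

\bibitem{HKZ} H.~Hedenmalm, B.~Korenblum and K.~Zhu, \emph{Theory of Bergman spaces},
Springer, 2000.

\bibitem{Iw} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math.
Soc., 2002.

\bibitem{Jo} V.~F.~R. Jones, \emph{Bergman space zero sets, modular forms, von Neumann algebras
and ordered groups}, Enseign. Math. 69 (2023), 5--36.

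\bibitem{Kn} A.~W. Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ.
Press, 1986.

\bibitem{Lu} G.~Lusztig, \emph{Novikov's higher signature and families of elliptic operators},
J. Differential Geom. 7 (1972), 229--256.

\bibitem{Ma} A.~Mattuck, \emph{Symmetric products and Jacobians}, Amer. J. Math. 83 (1961),
189--206.

\bibitem{Pa} R.~Parthasarathy, \emph{Dirac operator and the discrete series}, Ann. of Math. 96
(1972), 1--30.

\bibitem{Pe} A.~M. Perelomov, \emph{Coherent states for the Lobachevskian plane}, Funct. Anal.
Appl. 7 (1973), 215--222.

\bibitem{RV} J.~L. Romero and J.~T. van Velthoven, \emph{The density theorem for discrete series
representations restricted to lattices}, Expo. Math. 40 (2022), 265--301.

\bibitem{RVV} J.~L. Romero, J.~T. van Velthoven and F.~Voigtlaender, \emph{On dual molecules and
convolution-dominated operators}, J. Funct. Anal. 280 (2021), 108963.

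\bibitem{Se} K.~Seip, \emph{Beurling type density theorems in the unit disk}, Invent. Math. 113
(1993), 21--39.

\bibitem{Ta} C.~H. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension $4$},
J. Differential Geom. 44 (1996), 818--893.

\bibitem{TV} P.~C. Trombi and V.~S. Varadarajan, \emph{Asymptotic behaviour of eigenfunctions on
a semisimple Lie group: the discrete spectrum}, Acta Math. 129 (1972), 237--280.

\bibitem{We} E.~J. Weinberg, \emph{Multivortex solutions of the Ginzburg--Landau equations},
Phys. Rev. D 19 (1979), 3008--3012.

\bibitem{Zu} G.~Zuckerman, \emph{Tensor products of finite and infinite dimensional
representations of semisimple Lie groups}, Ann. of Math. 106 (1977), 295--308.

\end{thebibliography}

\end{document}
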